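\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\roi}{\mathcal O}
\newcommand{\HH}{\mathbf H}
\newcommand{\fr}[1]{\langle #1\rangle}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Simply connected homotopy types that force bad reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite set $S$ of primes we construct a simply connected smooth projective variety $X$ with the following property. No smooth projective variety with the real cohomology algebra of $X$ has potentially good reduction at a prime of $S$, or is even dominated by a variety that does. Nevertheless, the Galois representations attached to $X$ are crystalline, and unramified away from the coefficient prime.

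The proof recovers cyclic covers of the projective line from the relations among holomorphic forms, although there are no holomorphic $1$-forms. It then compares the places where the tame and the wild cohomology of these covers survive modulo $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Can the topology of a complex projective variety, taken by itself, prevent the variety from having a smooth reduction modulo $p$? We show that it can, even for simply connected varieties.

\subsection{Background}

Let $K$ be a finite extension of $\Q_p$. A smooth proper $K$-variety $X$ has \emph{good reduction} if it is the generic fibre of a smooth proper $\roi_K$-scheme. It has \emph{potentially good reduction} if this holds after a finite extension of $K$. Varieties are always geometrically connected.

Good reduction has strong consequences for cohomology. The representations $H^i(X_{\bar K},\Q_\ell)$ are unramified for $\ell\ne p$ and crystalline for $\ell=p$. Bhatt, Morrow and Scholze \cite{BMS} proved an integral refinement, which bounds the $p$-torsion in the singular cohomology of $X$ by the torsion in the crystalline cohomology of the special fibre. In the other direction, good reduction can be read off from the Galois action on cohomology for abelian varieties \cite{ST}, and from the Galois action on the fundamental group for curves \cite{Oda,AIK}.

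Each of these statements involves a Galois action or a special fibre in addition to the topological space $X(\C)$. One may ask what the space knows on its own. A large fundamental group can determine a variety up to conjugation, as it does for higher-dimensional ball quotients or for rigid varieties isogenous to a product \cite{Cat2}. In the simply connected case the real homotopy type is just the cohomology algebra \cite{DGMS}. Voisin \cite{Voi1,Voi2} discovered that this algebra can impose strong conditions on the Hodge structure, and Charles \cite{Cha} used her method to distinguish conjugate varieties. But conditions of this kind, such as the existence of extra endomorphisms, tend to produce complex multiplication, and hence Galois representations with potentially good reduction. We know of no earlier example of a simply connected projective homotopy type that rules out potentially good reduction at some prime.

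\subsection{Results}

\begin{theorem}\label{ThmA}
Let $S$ be a finite set of primes. There is a smooth projective variety $X$ over a number field $F_0\subset\C$, with $X(\C)$ simply connected, which has the following properties.
\begin{enumerate}
\item For every prime $\ell$, the representation $H^*(X_{\bar\Q},\Q_\ell)$ is unramified at all finite places of $F_0$ not above $\ell$, and crystalline at all places above $\ell$.
\item Let $p\in S$, let $K/\Q_p$ be finite, and let $X'$ be a smooth projective $K$-variety. Assume that, for some embedding $K\hookrightarrow\C$, there is an isomorphism of graded algebras
\[
H^*(X'(\C),\R)\cong H^*(X(\C),\R)\ .
\]
Then $X'$ does not have potentially good reduction. More strongly, no variety with potentially good reduction admits a dominant rational map to $X'_{\bar K}$.
\end{enumerate}
\end{theorem}

Part (ii) applies to $X$ itself, to its projective deformations, and to every smooth projective variety homotopy equivalent to it. Part (i) says that the usual necessary conditions for good reduction see nothing of this. Here is a formulation without valued fields.

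\begin{corollary}\label{CorA}
Let $\Lambda$ be a subring of $\C$, and suppose that some smooth projective $\Lambda$-scheme has complex fibre with the real cohomology algebra of $X(\C)$. Then every $p\in S$ is invertible in $\Lambda$.
\end{corollary}

Theorem~\ref{ThmA} combines a rigidity theorem over $\C$ with an obstruction at $p$. To state them, let $G=\mu_N$, and identify $b\in\Z/N$ with the character $\zeta\mapsto\zeta^b$. A \emph{triangle curve} is a smooth projective complex curve $C$ with a faithful action of $G$, such that $C/G\cong\PP^1$ and there are exactly three branch points. Such curves are defined over $\bar\Q$. The eigenspaces $H^1(C,\C)_b$ have dimension at most one. We write $\Sigma(C)$ for the set of $b$ with nonzero eigenspace; it contains $(\Z/N)^\times$. For $b\in\Sigma(C)$ we put $s_C(b)=1$ if the eigenspace is holomorphic, and $s_C(b)=-1$ otherwise.

\begin{theorem}\label{ThmB}
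Assume $|(\Z/N)^\times|\ge4$. Let $(C_t)_{t\in T}$ be a finite family of triangle curves, each with a point fixed by $G$. Assume that for some $t_1,t_2\in T$ the function $s_{C_{t_1}}s_{C_{t_2}}$ is not constant on $(\Z/N)^\times$. Let $G$ act diagonally on
\[
Y=\prod_{t\in T}C_t^{\,4N^2}\ ,
\]
and let $X\to Y/G$ be a projective resolution which is an isomorphism over the smooth locus. Then $X$ is simply connected.

Moreover, let $X'$ be a smooth complex projective variety with $H^*(X',\R)\cong H^*(X,\R)$ as graded algebras. Then there are triangle curves $C'_t$ with $\Sigma(C_t)\subset\Sigma(C_t')$, and signs $\eta_t=\pm1$, such that the following hold for all $t\neq t'$.
\begin{enumerate}
\item There is a dominant rational map $X'\dashrightarrow(C'_t\times C'_{t'})/G$.
\item One has $s_{C'_t}\,s_{C'_{t'}}=\eta_t\eta_{t'}\,s_{C_t}\,s_{C_{t'}}$ on $\Sigma(C_t)\cap\Sigma(C_{t'})$.
\end{enumerate}
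\end{theorem}

For a prime $p$, let $D_p\subset(\Z/N)^\times=\mathrm{Gal}(\Q(\mu_N)/\Q)$ be the decomposition group. Call an orbit of $D_p$ in $\Z/N$ \emph{tame} if its elements have order prime to $p$, and \emph{wild} otherwise. Given triangle curves $C,C'$, call an orbit $O$ \emph{unbalanced} if $O\subset\Sigma(C)\cap\Sigma(C')$ and $\sum_{b\in O}s_C(b)\ne\sum_{b\in O}s_{C'}(b)$.

\begin{theorem}\label{ThmC}
Let $C,C'$ be triangle curves for which $D_p$ has both a tame and a wild unbalanced orbit. Fix any embedding $\bar\Q\subset\bar\Q_p$. Then no variety with good reduction over a finite extension of $\Q_p$ dominates $(C\times C')/G$ over $\bar\Q_p$.
\end{theorem}

\begin{remark}
Theorem~\ref{ThmA} is an existence theorem, and its scope is much narrower than that of the general theory in \cite{BMS}. It makes no progress on semistable reduction or on the weight-monodromy conjecture. The dimension of $X$ is large and grows with $S$; we do not know whether one dimension works for all primes.
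\end{remark}

\subsection{Strategy of the proof}

The theorem of Castelnuovo and de Franchis, in the topological form given by Catanese \cite{Cat1}, produces maps to curves from $1$-forms whose products vanish. The variety $X'$ has no $1$-forms. Its cohomology does, however, contain classes that behave like the $G$-invariant products of $1$-forms on the factors of $Y$.

We first show that these classes have pure Hodge type on $X'$. The tool is Deligne's observation, used in \cite{Voi1}, that an irreducible component of a locus defined by the ring structure spans a Hodge substructure. The Hodge--Riemann relations then force many of the classes to be holomorphic. Next, we factor the corresponding forms into rational $1$-forms. This is possible after extracting one $N$-th root, so the missing $G$-cover reappears as a ramified cover of $X'$. The factors are closed and define maps to curves, and a dimension count shows that these are triangle curves.

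For Theorem~\ref{ThmC}, note that a smooth model determines one valuation of the function field, at which every transcendental class of the special fibre must survive. The tame cohomology of a triangle curve survives only above the Gauss valuation of $\PP^1$, and the wild cohomology never survives there. This is an elementary part of the picture of the reduction of Fermat quotients, for which see \cite{CM}. The unbalanced orbits provide transcendental classes of both kinds.

\subsection{Outline}

Section~\ref{sec:ex} constructs the curves, and Section~\ref{sec:obs} proves Theorem~\ref{ThmC}. Sections~\ref{sec:X} to~\ref{sec:rec} take place over $\C$ and prove Theorem~\ref{ThmB}. Section~\ref{sec:main} deduces Theorem~\ref{ThmA} and its corollary.

\section{Some examples}\label{sec:ex}

In this section we write down triangle curves whose orbits remain unbalanced after any change of signs allowed by Theorem~\ref{ThmB} (ii).

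\subsection{Cyclic covers of the line}

Let $G$ act faithfully on a smooth projective curve $C$, and let $b\ne0$. Computing the Euler characteristic of a rank one local system gives
\begin{equation}\label{eq:dim}
\dim H^1(C,\C)_b=2g(C/G)-2+n_b\ ,
\end{equation}
where $n_b$ is the number of branch points whose inertia group is not killed by $b$.

By Kummer theory, a triangle curve has an equation $y^N=x^{Na_0}(1-x)^{Na_1}$, with $G$ acting by $y\mapsto\zeta y$. Here $a_0$, $a_1$ and $a_\infty=-a_0-a_1$ are nonzero elements which generate $\frac1N\Z/\Z$. We denote this curve by $C(a_0,a_1)$. It has a $G$-fixed point if $a_0$ has order $N$. By \eqref{eq:dim}, $b\in\Sigma(C)$ exactly when $ba_0$, $ba_1$, $ba_\infty$ are all nonzero. For such $b$, put
\[
\nu(b)=\fr{ba_0}+\fr{ba_1}+\fr{ba_\infty}-1\in\{0,1\}\ ,
\]
where $\fr{\cdot}$ is the fractional part. The form $x^{\fr{ba_0}-1}(1-x)^{\fr{ba_1}-1}dx$ has character $b$ and is regular when $\nu(b)=0$. Since $\nu(b)+\nu(-b)=1$, we obtain
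\begin{equation}\label{eq:sign}
s_C(b)=(-1)^{\nu(b)}\ .
\end{equation}

\subsection{The curves attached to a prime}

\begin{proposition}\label{prop:curves}
Suppose that $p(p^4-1)$ divides $N$. There are triangle curves $C,C'$, each with a $G$-fixed point, and two $D_p$-orbits in $\Sigma(C)\cap\Sigma(C')$, one tame and one wild, such that each of the two orbits $O$ has even cardinality and satisfies
\[
\prod_{b\in O}s_C(b)s_{C'}(b)=-1\ .
\]
\end{proposition}

\begin{proof}
Put $m=p^4-1$ and $n=pm$. For $0<\beta<m-1$, choose $a_0,a_1\in\frac1N\Z/\Z$ with $a_0$ of order $N$ and
\[
\tfrac Nn\,a_0=\tfrac1m+\tfrac1p\ ,\qquad \tfrac Nn\,a_1=\tfrac\beta m\ .
\]
Consider the characters $b=\frac Nn c$, where $c\in\Z/n$ is a power of $p$ modulo $m$. Those with $p\mid c$ form a tame orbit $O_1$ with $4$ elements. The others form a wild orbit $O_2$ with $4(p-1)$ elements. Both orbits lie in $\Sigma(C(a_0,a_1))$.

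Let $\delta(\beta)$ be the sum of the digits of $\beta$ in base $p$. Multiplication by $p$ modulo $m$ rotates the four digits, so $\sum_{k=0}^3\fr{p^k\beta/m}=\delta(\beta)/(p-1)$. It follows that
\[
\sum_{b\in O_1}\nu(b)=\frac{1+\delta(\beta)-\delta(1+\beta)}{p-1}\ .
\]
For $O_2$ we use the identity $\sum_{j=1}^{p-1}\fr{z+j/p}=\fr{pz}-\fr z+(p-1)/2$. After summing over the four powers of $p$, the terms $\fr{pz}-\fr z$ cancel. So the sums of $\fr{ba_0}$ and of $\fr{ba_\infty}$ over $O_2$ both equal $2(p-1)$, and
\[
\sum_{b\in O_2}\nu(b)=\delta(\beta)\ .
\]
For $\beta=p$ the two displayed sums are $0$ and $1$. For $\beta=(p-1)(1+p^2)$ we have $\delta(\beta)=2(p-1)$ and $\delta(1+\beta)=p$, so they are $1$ and $2(p-1)$. Take for $C$ and $C'$ the curves given by these two values of $\beta$, and apply \eqref{eq:sign}.
\end{proof}

\begin{lemma}\label{lem:aux}
If $4\mid N$ and $N\geq 8$, then for $C=C(\frac1N,\frac1N)$ and $C'=C(\frac1N,\frac2N)$ the function $s_Cs_{C'}$ is not constant on $(\Z/N)^\times$.
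\end{lemma}

\begin{proof}
By \eqref{eq:sign}, it takes the value $1$ at $b=1$ and the value $-1$ at the unit $b=N/2-1$.
\end{proof}

\section{An obstruction to good reduction}\label{sec:obs}

We now prove Theorem~\ref{ThmC}. Fix a prime $\ell\ne p$ and an embedding $\bar\Q\subset\bar\Q_\ell$. For a field $L$ of characteristic $\neq\ell$, write
\[
\HH^n(L)=\big(\varprojlim_k H^n(L,\Z/\ell^k)\big)\otimes_{\Z_\ell}\bar\Q_\ell\ .
\]
We use three standard facts.
\begin{enumerate}
\item[(a)] Restriction to a finite extension of $L$ is injective on $\HH^n$.
\item[(b)] If $L$ is henselian with value group $\Q$ and residue field $\kappa$ of characteristic $p$, then its inertia group is pro-$p$. Hence $\HH^n(\kappa)=\HH^n(L)$.
\item[(c)] If $W$ is smooth and proper over an algebraically closed field, with function field $L$, then the kernel of $H^2(W,\bar\Q_\ell)\to\HH^2(L)$ is $\mathrm{NS}(W)\otimes\bar\Q_\ell(-1)$. This follows from the Kummer sequence and the injectivity of $\mathrm{Br}(W)\to\mathrm{Br}(L)$.
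\end{enumerate}

\subsection{Where the cohomology of a triangle curve survives}

Let $C$ be a triangle curve over $\bar\Q_p$, with coordinates $x,y$ as in Section~\ref{sec:ex}. Let $v_0$ be the Gauss valuation of $\bar\Q_p(x)$.

\begin{lemma}\label{lem:support}
Let $v$ be a valuation of $\bar\Q_p(C)$ which extends that of $\bar\Q_p$ and has value group $\Q$, and let $L$ be the henselization. The map $H^1(C,\bar\Q_\ell)_b\to\HH^1(L)$ is zero in each of the following cases:
\begin{enumerate}
\item $b$ has order prime to $p$, and $v$ does not lie above $v_0$;
\item $b$ has order divisible by $p$, and $v$ lies above $v_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P\subset G$ be the $p$-Sylow subgroup. The cover $C/P\to\PP^1$ is Galois of degree prime to $p$ and unramified outside $0,1,\infty$. It therefore extends to a finite cover $\mathcal C\to\PP^1_{\bar\Z_p}$, with $\mathcal C$ smooth, which is separable on the special fibre.

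In case (i), the classes in question come from $H^1(\mathcal C,\bar\Q_\ell)$. The centre of $v$ on $\mathcal C$ is a closed point, with residue field $\bar{\mathbb F}_p$. So the classes vanish on the residue field of $v$, hence on the henselian valuation ring, and hence on $L$.

In case (ii), note that $x^{Na_0}(1-x)^{Na_1}$ is not a $p$-th power in $\bar{\mathbb F}_p(x)$, because $a_0,a_1$ generate $\frac1N\Z/\Z$. It does not become one in a separable extension. Thus the residue extension of $C\to C/P$ at $v$ is purely inseparable of degree $|P|$. It follows that $P$ fixes $v$ and acts trivially on its residue field. By (b) it acts trivially on $\HH^1(L)$, whereas $b$ is nontrivial on $P$.
\end{proof}

\subsection{Frobenius eigenvalues}

The eigenspaces of a triangle curve have dimension at most one, so its Jacobian has complex multiplication. It therefore has potentially good reduction everywhere \cite{ST}. Let $K/\Q_p$ be a finite extension over which $C,C'$ and their $G$-actions are defined and both Jacobians have good reduction. Let $q$ be the order of the residue field.

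\begin{lemma}\label{lem:frob}
If $b$ lies in an unbalanced orbit, then geometric Frobenius acts on the line $H^1(C,\bar\Q_\ell)_b\otimes H^1(C',\bar\Q_\ell)_{-b}$ by an eigenvalue which is not $q$ times a root of unity.
\end{lemma}

\begin{proof}
Let $d$ be the order of $b$, and identify the characters of order $d$ with the embeddings of $\Q(\mu_d)$. These characters cut out isogeny factors of the two Jacobians with complex multiplication by $\Q(\mu_d)$. Their CM types are $\Phi=\{s_C=1\}$ and $\Phi'=\{s_{C'}=1\}$. Let $\pi,\pi'\in\Q(\mu_d)$ be their Frobenius endomorphisms. The eigenvalue is a conjugate of $\pi\bar\pi'=q\pi/\pi'$.

For a place $w\mid p$ of $\Q(\mu_d)$, let $H_w$ be the set of embeddings into $\bar\Q_p$ which induce $w$. The Shimura--Taniyama formula \cite[Lemme 5]{Tate} states that
\[
w(\pi)/w(q)=|\Phi\cap H_w|/|H_w|\ ,
\]
and likewise for $\pi'$. The sets $H_w$ are the $D_p$-orbits of characters of order $d$. One of them is unbalanced, so $w(\pi/\pi')\ne0$ for some $w$.
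\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmC}]
Suppose that $\mathcal W$ is smooth and proper over $\roi_K$, and that its geometric generic fibre $W$ dominates $(C\times C')/G$. Let $F$ be the function field of $W$. Let $F'$ be a compositum of $F$ and $\bar\Q_p(C\times C')$ over the function field of the quotient. Then $F'/F$ is Galois with group a subgroup of $G$. Choose a smooth projective model $W'$ of $F'$ with morphisms $f:W'\to W$ and $g:W'\to C\times C'$. We enlarge $K$ so that everything is defined over it and Lemma~\ref{lem:frob} applies.

The generic point of the geometric special fibre $W_0$ defines a valuation of $F$, with value group $\Q$ and residue field $\bar{\mathbb F}_p(W_0)$. Extend it to $F'$, and let $v$ be its restriction to $\bar\Q_p(C)$. If $v$ lies above $v_0$, choose $b$ in a wild unbalanced orbit. Otherwise choose $b$ in a tame unbalanced orbit. Let $u\otimes u'$ span the line of Lemma~\ref{lem:frob}, and put
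\[
z=[F':F]^{-1}f_*g^*(u\otimes u')\in H^2(W,\bar\Q_\ell)\ .
\]
Since $u\otimes u'$ is $G$-invariant, $z$ and $u\otimes u'$ have the same image in $\HH^2(F')$. This image is nonzero. Otherwise the nonzero class $g^*(u\otimes u')$ would lie in $\mathrm{NS}(W')\otimes\bar\Q_\ell(-1)$ by (c), contradicting Lemma~\ref{lem:frob}. Thus $z$ is a Frobenius eigenvector whose eigenvalue is not $q$ times a root of unity.

By Lemma~\ref{lem:support}, $u$ vanishes over the henselization of $F'$. Hence so does $z$. By (a) and (b), the specialization of $z$ in $H^2(W_0,\bar\Q_\ell)$ vanishes at the generic point of $W_0$. By (c) it lies in $\mathrm{NS}(W_0)\otimes\bar\Q_\ell(-1)$. All Frobenius eigenvalues on this space are $q$ times roots of unity, which is a contradiction.
\end{proof}

\section{The variety $X$}\label{sec:X}

In this section and the next two we keep the hypotheses of Theorem~\ref{ThmB}. We number the factors as $Y=C_1\times\cdots\times C_r$, and call the element $t\in T$ from which $C_i$ comes the \emph{type} of the index $i$. We abbreviate $\Sigma_i=\Sigma(C_i)$ and $s_i=s_{C_i}$. A nontrivial element of $G$ has finitely many fixed points on $Y$, so $Z=Y/G$ has finitely many singular points.

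\begin{lemma}\label{lem:pi1}
The variety $X$ is simply connected.
\end{lemma}

\begin{proof}
Resolving quotient singularities does not change the fundamental group \cite[Theorem 7.8]{Kol}, so it is enough to consider $Z$. Let $\Delta_i$ be the orbifold fundamental group of $C_i/G$. It is a triangle group, and an extension of $G$ by $\pi_1(C_i)$. The space $Z$ is the quotient of the universal cover of $Y$ by the group $\Gamma\subset\prod_i\Delta_i$ of tuples whose entries have the same image in $G$. By \cite{Arm}, $\pi_1(Z)=\Gamma/\Gamma_0$, where $\Gamma_0$ is generated by the elements having a fixed point.

Fix a generator $\zeta$ of $G$. As $C_i$ has a $G$-fixed point, $\Delta_i$ is generated by two elements $x_i,y_i$ having fixed points, where $x_i$ has order $N$ and maps to $\zeta$. Say $y_i$ maps to $\zeta^k$. Then $\Gamma_0$ contains $(x_j)_j$, and also the tuple with entry $y_i$ in position $i$ and entries $x_j^k$ elsewhere. So it contains $y_ix_i^{-k}$, placed in position $i$. Since $\Gamma$ surjects onto $\Delta_i$, it contains the normal closure of this element in $\Delta_i$. That normal closure is $\pi_1(C_i)$, because the quotient by it is generated by $x_i$. Hence $\Gamma_0=\Gamma$.
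\end{proof}

Write $H=H^*(X,\C)$ and $R=H^*(Z,\C)=H^*(Y,\C)^G$. For $0<k\le2r-2$, let $E^k\subset H^k$ be the space of classes which vanish on the complement of the exceptional locus.

\begin{lemma}\label{lem:RE}
The algebra $R$ embeds in $H$, and $H^k=R^k\oplus E^k$ for $0<k\le2r-2$. In these degrees the projection to $R$ is multiplicative, and $R^{>0}\cdot E=0$. For $0<k<r$ one has
\[
R^k=\{x\in H^k\mid x\cdot E^2=0\}\ .
\]
\end{lemma}

\begin{proof}
The space $Z$ is a rational homology manifold. So $R$ satisfies Poincar\'e duality and embeds in $H$, and removing finitely many points from $Z$ does not change its cohomology in degrees $\le2r-2$. This gives the decomposition, and identifies the projection with restriction to the smooth locus. Classes in $E$ are supported on the exceptional fibres, on which $R^{>0}$ vanishes. Hence $R^{>0}\cdot E=0$. Finally, an ample class acts on $E^k$ through its component in $E^2$, and it acts injectively for $k<r$ by the hard Lefschetz theorem.
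\end{proof}

Let $e_i\in R^2$ be the pullback of the class of a point of $C_i$. Choose generators $u_{i,b}$ of $H^1(C_i,\C)_b$, for $b\in\Sigma_i$, such that
\begin{equation}\label{eq:norm}
u_{i,-b}=\bar u_{i,b}\ ,\qquad \sqrt{-1}\,u_{i,b}\,u_{i,-b}=s_i(b)\,e_i\ .
\end{equation}
We have $u_{i,b}u_{i,b'}=0$ unless $b+b'=0$. A \emph{monomial} with support $I$ is a product $\prod_{i\in I}u_{i,b_i}$ with $\sum_{i\in I}b_i=0$. Let $H_I\subset R$ be the span of the monomials with support $I$. For $0<|I|<r$, Lemma~\ref{lem:RE} and the K\"unneth formula give
\begin{equation}\label{eq:HI}
H_I=\{x\in H^{|I|}\mid x\cdot E^2=0,\ xe_i=0\text{ for all }i\in I\}\ .
\end{equation}

\section{Hodge structures on the cohomology algebra}\label{sec:hodge}

Fix $X'$ as in Theorem~\ref{ThmB}, and identify $H^*(X',\R)$ with $H^*(X,\R)$. From now on all Hodge types refer to $X'$. The circle group $U(1)$ acts on $H^*(X',\R)$ by algebra automorphisms, with $z$ acting on $H^{a,b}$ by $z^{a-b}$. Our aim in this section is to determine the Hodge types of the monomials.

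\subsection{Monomials have pure type}

\begin{lemma}\label{lem:split}
The subspaces $R^2$ and $E^2$ are stable under $U(1)$.
\end{lemma}

\begin{proof}
We use Harrison's centre of a form \cite{Har}. Let $\mathcal A$ be the space of endomorphisms $\phi$ of $H^2$ with $\phi(x)y=x\phi(y)$ for all $x,y\in H^2$. For $\phi,\psi\in\mathcal A$ and $x,y,z\in H^2$,
\[
(\phi\psi x)\,y\,z=x\,(\phi y)\,(\psi z)=(\psi\phi x)\,y\,z\ .
\]
By hard Lefschetz, $\phi\psi=\psi\phi$. Thus $\mathcal A$ is a finite-dimensional commutative algebra, and it has finitely many idempotents. The connected group $U(1)$ acts on $\mathcal A$ by conjugation, so it fixes each idempotent. The projector onto $E^2$ along $R^2$ is one of them.
\end{proof}

\begin{lemma}\label{lem:e}
Each $e_i$ has type $(1,1)$.
\end{lemma}

\begin{proof}
For $i\ne j$, put $S_{ij}=\C e_i\oplus\C e_j\oplus H_{\{i,j\}}$. The elements of square zero in $S_{ij}$ form an irreducible nondegenerate quadric cone $Q_{ij}$. We claim that $Q_{ij}$ is an irreducible component of $\{x\in R^2\mid x^2=0\}$.

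Let $n=|\Sigma_i\cap\Sigma_j|\ge4$, and consider
\[
x=e_i-\tfrac n2e_j+\sum_{b\in\Sigma_i\cap\Sigma_j}c_b\,u_{i,b}u_{j,-b}\ ,\qquad\text{where }c_bc_{-b}=-s_i(b)s_j(b)\ .
\]
By \eqref{eq:norm}, $x^2=0$. Multiplication by $x$ maps $H^1(C_i\times C_j)$ to $H^3(C_i\times C_j)$ and preserves characters. For $b\in\Sigma_i\cap\Sigma_j$, its determinant in the bases $(u_{i,b},u_{j,b})$ and $(e_ju_{i,b},e_iu_{j,b})$ is $1-n/2$. For $b$ in only one of $\Sigma_i,\Sigma_j$, it is multiplication by $-n/2$ or by $1$. So this map is injective. By the K\"unneth formula, the annihilator of $x$ in $R^2$ lies in $S_{ij}$. This annihilator is the tangent space at $x$ to the scheme $\{x^2=0\}$, and it is therefore equal to the tangent space of $Q_{ij}$ at its smooth point $x$. This proves the claim.

Since $U(1)$ is connected, it preserves $Q_{ij}$ and its span $S_{ij}$. So it preserves $\C e_i=S_{ij}\cap S_{ik}$. A real class of degree two and of pure type has type $(1,1)$.
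\end{proof}

\begin{lemma}\label{lem:pure}
Every monomial of degree at most $N$ has pure Hodge type.
\end{lemma}

\begin{proof}
By \eqref{eq:HI} and the previous two lemmas, the spaces $H_I$ are stable under $U(1)$. Given $i\ne j$, choose a third index $k$ of the same type as $j$. An element $x\in H_{\{i,j\}}$ defines a pairing
\[
H_{\{j,k\}}\times H_{\{k,i\}}\to\C\,e_ie_je_k\ ,\qquad(y,z)\mapsto xyz\ .
\]
Its rank is the number of monomials occurring in $x$. So the lines spanned by monomials are exactly the lines on which the rank is one. There are finitely many of them, and hence each is stable.

Now let $|I|\le N$, $i\in I$ and $b\in\Sigma_i$. Choose $k\notin I$ of the same type as $i$. The monomials in $H_I$ which contain $u_{i,b}$ span the common annihilator in $H_I$ of the classes $u_{i,b'}u_{k,-b'}$ with $b'\ne-b$. This span is therefore stable. Intersecting over $i\in I$ gives the result.
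\end{proof}

\subsection{The Hodge types}

If a nonzero class $x$ has type $(a,b)$, write $w(x)=a$.

\begin{lemma}\label{lem:h}
There are rational numbers $h(i,b)$, for $b\in\Sigma_i$, such that
\[
w\Big(\prod_{i\in I}u_{i,b_i}\Big)=\sum_{i\in I}h(i,b_i)
\]
for all monomials of degree at most $N$. They satisfy $h(i,b)+h(i,-b)=1$.
\end{lemma}

\begin{proof}
Put $d_b(j,i)=w(u_{j,b}u_{i,-b})-1$. Complex conjugation gives $d_b(i,j)=-d_b(j,i)$. Suppose that $m'$ is obtained from a monomial $m$ by replacing a factor $u_{i,b}$ by $u_{j,b}$, where $j$ is a new index. Then $m\cdot u_{j,b}u_{i,-b}$ is a nonzero multiple of $e_im'$, so
\begin{equation}\label{eq:move}
w(m')=w(m)+d_b(j,i)\ .
\end{equation}
In degree two this reads $d_b(j,k)=d_b(j,i)+d_b(i,k)$. Hence $d_b(j,i)=h(j,b)-h(i,b)$ for a function $h(\cdot,b)$, unique up to an additive constant.

By \eqref{eq:move}, the error $w(m)-\sum h(i,b_i)$ is unchanged by such replacements. We can thus choose the constants so that it vanishes on all monomials $\prod_{i\in I}u_{i,b}$ with $|I|=N$. Given an arbitrary $m$ of degree at most $N$, use replacements to make $N$ copies of $m$ with disjoint supports. Their product can be regrouped as a product of monomials of degree $N$, each involving a single character. So $N$ times the error of $m$ is zero. The last assertion follows by applying the formula to $u_{j,b}u_{i,-b}$.
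\end{proof}

\begin{lemma}\label{lem:HR}
There are signs $\eta_i$ such that, for $b\in\Sigma_i\cap\Sigma_j$,
\[
|h(i,b)-h(j,b)|=\begin{cases}0&\text{if }\eta_is_i(b)=\eta_js_j(b)\ ,\\ 1&\text{otherwise.}\end{cases}
\]
\end{lemma}

\begin{proof}
Let $\kappa$ be a K\"ahler class on $X'$, and put $\langle x,y\rangle=\int_{X'}xy\kappa^{r-2}$. This form is Lorentzian on $H^{1,1}(X',\R)$, and the $e_i$ are pairwise non-proportional isotropic vectors. Choose $\eta_i$ with $\langle\eta_ie_i,\kappa\rangle>0$. Then $\langle\eta_ie_i,\eta_je_j\rangle>0$ for $i\ne j$.

Let $x=u_{i,b}u_{j,-b}$, so that $w(x)=1+h(i,b)-h(j,b)$. By \eqref{eq:norm}, $x\bar x=-s_i(b)s_j(b)e_ie_j$. Hence $\langle x,\bar x\rangle$ has the sign of $-\eta_is_i(b)\,\eta_js_j(b)$. If $x$ has type $(2,0)$ or $(0,2)$, then $\langle x,\bar x\rangle>0$. If $x$ has type $(1,1)$, then $\langle x,\bar x\rangle<0$, because $x$ is orthogonal to the positive vector $\eta_ie_i+\eta_je_j$.
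\end{proof}

For each $t\in T$, choose a set $I_t$ of $2N^2$ indices of type $t$ on which $\eta_i$ takes a constant value $\eta_t$. By Lemma~\ref{lem:HR}, $h(\cdot,b)$ is constant on each $I_t$.

\begin{proposition}\label{prop:AB}
For $i\in\bigcup_tI_t$ and $b\in\Sigma_i$, one has $h(i,b)\in\{0,1\}$. Moreover, there is a unit $a\in(\Z/N)^\times$ for which both sets
\[
A=\Big\{i\in\bigcup_tI_t\ \Big|\ h(i,a)=1\Big\}\ ,\qquad B=\Big\{j\in\bigcup_tI_t\ \Big|\ h(j,a)=0\Big\}
\]
have at least $2N^2$ elements.
\end{proposition}

\begin{proof}
By the hypothesis of Theorem~\ref{ThmB}, there is a unit $a$ with $\eta_{t_1}s_{C_{t_1}}(a)\ne\eta_{t_2}s_{C_{t_2}}(a)$. The values of $h(\cdot,a)$ on $I_{t_1}$ and $I_{t_2}$ then differ by $1$. Both lie in $[0,1]$, because $0\le w(\prod_{i\in I}u_{i,a})\le N$ when $|I|=N$. So they are $0$ and $1$, which proves the second assertion.

For $b\ne0$, let $k(b)$ be the integer with $0<k(b)<N$ and $b+k(b)a=0$. Take $J\subset B\setminus\{i\}$ with $|J|=k(b)$. Then $h(i,b)=w(u_{i,b}\prod_{j\in J}u_{j,a})$ is a nonnegative integer. The same is true of $h(i,-b)=1-h(i,b)$.
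\end{proof}

\section{Recovering the curves}\label{sec:rec}

We finish the proof of Theorem~\ref{ThmB}. Unless stated otherwise, indices in this section lie in $A\cup B$. We keep the notation $a$ and $k(b)$, and put $\Phi_i=\{b\in\Sigma_i\mid h(i,b)=1\}$. Write
\[
\alpha_i=u_{i,a}\quad(i\in A)\ ,\qquad\beta_j=u_{j,-a}\quad(j\in B)\ ,\qquad\alpha_J=\prod_{i\in J}\alpha_i\quad(J\subset A)\ .
\]
Call a monomial $m=\prod u_{i,b_i}$ \emph{holomorphic} if it has degree at most $N$ and $b_i\in\Phi_i$ for all $i$. By Lemma~\ref{lem:h}, it is the class of a unique holomorphic form $\omega(m)$ on $X'$. Holomorphic forms inject into cohomology, so wedge products of the $\omega(m)$ satisfy exactly the same $\C$-linear relations as the corresponding products in $R$.

Let $F=\C(X')$. We regard forms as elements of the exterior algebra of the $F$-vector space $\Omega=\Omega^1_{F/\C}$. We repeatedly use the following fact, which one sees by expanding in a basis.
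\begin{enumerate}
\item[$(*)$] Let $v_0,\dots,v_n$ be the wedge products of $n+1$ disjoint nonempty subsets of a linearly independent set of $1$-forms. An $n$-form annihilated by all the $v_k$ is zero.
\end{enumerate}

\subsection{Factoring the holomorphic forms}

\begin{lemma}\label{lem:lines}
There are $\lambda_i\in\Omega$ such that $\omega(\alpha_i\beta_j)=\lambda_i\wedge\lambda_j$ for all $i\in A$ and $j\in B$. Any $2N^2$ of the $\lambda_i$ are linearly independent.
\end{lemma}

\begin{proof}
The form $\omega_{ij}=\omega(\alpha_i\beta_j)$ is nonzero and has square zero, so it defines a plane $P_{ij}\subset\Omega$. Two of these planes meet nontrivially exactly when they have an index in common. Planes with pairwise disjoint pairs of indices are in direct sum.

Fix $i$. The planes $P_{ij}$, $j\in B$, are distinct and meet pairwise. So either they contain a common line, or they lie in a space $U$ of dimension three. In the second case, choose distinct $i,i',i''$ and distinct $j,j',j''$. Then $U$ contains $P_{ij}$ and meets both $P_{i'j'}$ and $P_{i''j''}$, so $\dim U\geq4$, which is absurd. Hence the planes $P_{ij}$ contain a common line $L_i$. Symmetrically, for fixed $j$ they contain a common line $L_j$. As $L_i\subset P_{ij'}$ and $L_j\subset P_{i'j}$, these lines are distinct, and $P_{ij}=L_i\oplus L_j$. Any $2N^2$ indices can be covered by disjoint pairs $(i,j)\in A\times B$, so the corresponding lines are independent.

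Choose generators $\lambda_i$ of the lines, and write $\omega_{ij}=f_{ij}\lambda_i\wedge\lambda_j$. The relation $\omega_{ij}\wedge\omega_{i'j'}=-\omega_{ij'}\wedge\omega_{i'j}$ gives $f_{ij}f_{i'j'}=f_{ij'}f_{i'j}$. So the matrix $(f_{ij})$ has rank one, and we can rescale the generators to make all $f_{ij}=1$.
\end{proof}

\begin{proposition}\label{prop:theta}
There is a field $F'=F(\tau)$ with $\tau^N\in F^\times$, and there are forms $\theta_{i,b}\in\tau^{-k(b)}F^\times\lambda_i$ for $b\in\Phi_i$, such that
\[
\omega\Big(\prod_{i\in I}u_{i,b_i}\Big)=\bigwedge_{i\in I}\theta_{i,b_i}
\]
for every holomorphic monomial. All the $\theta_{i,b}$ are closed.
\end{proposition}

\begin{proof}
Let $m$ be a holomorphic monomial with support $I$. If $i\in I\cap A$, then $m\,\alpha_i\beta_j=0$ for all $j\in B$, since $-a\notin\Phi_i$. By $(*)$, $\omega(m)\wedge\lambda_i=0$. The same holds for $i\in I\cap B$. Therefore
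\[
\omega(m)=f(m)\bigwedge_{i\in I}\lambda_i
\]
for some $f(m)\in F^\times$, which does not depend on the order of the factors. If a product of holomorphic monomials with disjoint supports, of total degree at most $2N^2$, is regrouped into other holomorphic monomials, then the product of the values of $f$ does not change. Since $f(\alpha_i\beta_j)=1$, it follows that replacing a factor $\alpha_i$ of $m$ by an $\alpha_{i'}$ with $i'\notin I$ does not change $f(m)$.

In particular, $f(\alpha_J)$ is the same for all $J$ with $|J|=N$. Let $\tau$ be an $N$-th root of it, and put
\[
\theta_{i,b}=\tau^{-k(b)}f(u_{i,b}\alpha_J)\,\lambda_i\ ,\qquad J\subset A\setminus\{i\}\ ,\ |J|=k(b)\ .
\]
This does not depend on $J$. For $m=\prod u_{i,b_i}$, write $\sum k(b_i)=cN$. Choose the sets $J_i$ disjoint from each other and from $I$. Regrouping $\prod_i(u_{i,b_i}\alpha_{J_i})$ gives $\prod_if(u_{i,b_i}\alpha_{J_i})=f(m)\tau^{cN}$. This is the desired factorization.

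For $i\in A$, abbreviate $\theta_i=\theta_{i,a}=\tau\lambda_i$, and put $\theta_J=\bigwedge_{i\in J}\theta_i$. Holomorphic forms on $X'$ are closed, so $d\theta_J=0$ when $|J|=N$. Hence $\theta_i\wedge d\theta_i\wedge\theta_{J'}=0$ for every $J'\subset A\setminus\{i\}$ with $|J'|=N-1$. By $(*)$ we get $\theta_i\wedge d\theta_i=0$, so $d\theta_i=\mu_i\wedge\theta_i$ for some $1$-form $\mu_i$.

Closedness of $\theta_J$ now says that $\sum_{i\in J}\mu_i$ lies in the span of the $\theta_j$, $j\in J$. Applying this to all $N$-element subsets of a set $\tilde J$ with $N+1$ elements shows that each $\mu_i$, $i\in\tilde J$, lies in the span of the $\theta_j$, $j\in\tilde J$. Taking two such sets which meet only in $i$, we find $\mu_i\in F'\theta_i$. Thus $d\theta_i=0$.

Finally, for any $i$ and $b\in\Phi_i$, the form $\theta_{i,b}\wedge\theta_J$ with $|J|=k(b)$ is closed. So $d\theta_{i,b}\wedge\theta_J=0$ for all such $J$, and $(*)$ gives $d\theta_{i,b}=0$.
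\end{proof}

\subsection{The maps to curves}

Fix $t$. The set $\Phi_i$ is the same for all $i\in I_t$, and it contains two distinct elements $b,b'$. We claim that $\theta_{i,b'}/\theta_{i,b}$ is constant for at most one $i\in I_t$. Indeed, suppose that it is constant for two indices $i$ and $l$. Choose disjoint $J,J'\subset A\setminus\{i,l\}$ with $|J|=k(b)$ and $|J'|=k(b')$. The linearly independent classes
\[
(u_{i,b}\alpha_J)(u_{l,b'}\alpha_{J'})\qquad\text{and}\qquad(u_{i,b'}\alpha_{J'})(u_{l,b}\alpha_J)
\]
would then be represented by forms proportional over $\C$, which is impossible. We discard the exceptional index of each $I_t$, if there is one.

For each remaining $i$, the function $\rho=\theta_{i,b'}/\theta_{i,b}$ is nonconstant. Since both forms are closed, $d\rho\in F'\lambda_i$. So the field
\[
F_i=\{g\in F'\mid dg\in F'\lambda_i\}
\]
is the algebraic closure of $\C(\rho)$ in $F'$. It is the function field of a smooth projective curve $C'_i$, and it is stable under $\mathrm{Gal}(F'/F)$. A closed form $g\,d\rho$ has $g\in F_i$. Hence every $\theta_{i,b}$ is a rational $1$-form on $C'_i$.

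\begin{lemma}\label{lem:regular}
The forms $\theta_{i,b}$ are regular on $C_i'$, and $[F':F]=N$.
\end{lemma}

\begin{proof}
For a dominant rational map of smooth complex projective varieties, a rational form on the target is regular if and only if its pullback is regular. Let $Y'$ be a smooth projective model of $F'$, and let $J\subset A\setminus\{i\}$ have $k(b)$ elements. By the independence of the $\lambda_j$, the variety $Y'$ dominates $C_i'\times\prod_{j\in J}C'_j$. The form $\theta_{i,b}\wedge\theta_J$ is regular on $X'$, hence on $Y'$, hence on this product of curves. So $\theta_{i,b}$ is regular.

Let $d=[F':F]$. Then $d\mid N$ and $\tau^d\in F$. For $J\subset A$ with $|J|=d$, the form $\theta_J$ is therefore defined on $X'$, and it is regular there. It follows that a monomial $\alpha_{J}$ with $|J|=N$ is a product of $N/d$ classes in $H^d$. By Lemma~\ref{lem:RE}, it is a product of $N/d$ classes in $R^d$.

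Consider the $G$-equivariant algebra homomorphism from $H^*(Y,\C)$ to the exterior algebra on the $\alpha_i$, $i\in A$, which kills all other $u_{j,b}$ and all $e_j$, for $1\le j\le r$. It does not kill $\alpha_J$. If $d<N$ it kills $R^d$, since $G$ acts on the degree $d$ part of the target by the nontrivial character $da$. Hence $d=N$.
\end{proof}

We identify $G$ with $\mathrm{Gal}(F'/F)$ by letting $\zeta$ send $\tau$ to $\zeta^a\tau$. Then $G$ acts on each $C'_i$, and $\theta_{i,b}$ has character $-k(b)a=b$. The action is faithful, because $\Phi_i$ contains $a$ or $-a$.

\begin{proposition}\label{prop:triangle}
Each $C_i'$ is a triangle curve.
\end{proposition}

\begin{proof}
First, every class of type $(2,0)$ lies in $R^2$. Indeed, its component in $E^2$ has type $(2,0)$ by Lemma~\ref{lem:split}. This component is annihilated by all $\alpha_k\beta_l$, so the corresponding form vanishes by $(*)$.

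Let $\xi$ be a regular $1$-form on $C_i'$ of character $c\in\{a,-a\}$. Choose $j\ne i$ with $-c\in\Phi_j$. The form $\xi\wedge\theta_{j,-c}$ is $G$-invariant and regular, so it is a holomorphic $2$-form on $X'$. Let $x\in R^2$ be its class. The form is a multiple of $\lambda_i\wedge\lambda_j$. Hence $x\,\alpha_k\beta_l=0$ whenever $\{k,l\}$ contains $i$ or $j$. Multiplying by the conjugate of $\alpha_k\beta_l$ gives $xe_ke_l=0$ for these pairs. Each K\"unneth component of $x$ involves at most two factors of $Y$, so varying the pair shows that $xe_i=xe_j=0$. By \eqref{eq:HI}, $x\in H_{\{i,j\}}$.

As $x$ has type $(2,0)$, it is a combination of holomorphic monomials. That is,
\[
\xi\wedge\theta_{j,-c}=\sum_{b\in\Phi_i,\ -b\in\Phi_j}c_b\,\theta_{i,b}\wedge\theta_{j,-b}\ ,\qquad c_b\in\C\ .
\]
This is an identity in $H^0(C'_i,\Omega^1)\otimes H^0(C'_j,\Omega^1)$. Comparing characters in the second factor shows that $\xi\in\C\theta_{i,c}$ if $c\in\Phi_i$, and that $\xi=0$ otherwise.

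Exactly one of $\pm a$ lies in $\Phi_i$, so $\dim H^1(C_i',\C)_a=1$. Since $a$ is faithful, \eqref{eq:dim} shows that $C'_i/G$ has either genus zero and three branch points, or genus one and one branch point. An abelian cover cannot have exactly one branch point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmB}]
Simple connectivity is Lemma~\ref{lem:pi1}. For each $t$, choose one of the remaining indices $i\in I_t$, and put $C'_t=C'_i$. The forms $\theta_{i,b}$ and their conjugates show that $\Sigma(C_t)\subset\Sigma(C_t')$, and that for $b\in\Sigma(C_t)$ one has $s_{C'_t}(b)=1$ exactly when $h(i,b)=1$. So (ii) is a restatement of Lemma~\ref{lem:HR}. For $t\neq t'$, the rational map $Y'\dashrightarrow C'_t\times C'_{t'}$ is dominant and $G$-equivariant. Passing to the quotient by $G$ gives (i).
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{ThmA}]
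We may assume that $S$ is nonempty. Put $N=4\prod_{p\in S}p(p^4-1)$. Let $(C_t)$ consist of the two curves of Lemma~\ref{lem:aux} and, for each $p\in S$, the two curves of Proposition~\ref{prop:curves}. This family satisfies the hypotheses of Theorem~\ref{ThmB}.

Each singularity of $Y/G$ is formally an isolated cyclic quotient singularity. It has a projective toric resolution, obtained by blowing up an ideal cosupported at the singular point. Blowing up these ideals gives a smooth projective variety $X$ over $\bar\Q$, which is simply connected by Theorem~\ref{ThmB}.

The exceptional fibres are paved by affine spaces, by the Bia{\l}ynicki-Birula decomposition. So the summand $E$ of Lemma~\ref{lem:RE} is spanned by algebraic classes. The summand $R$ is contained in the cohomology of $Y$. Choose a number field $F_0$ over which $X$, the $G$-curves $C_t$ and cycles spanning $E$ are defined, and over which the CM Jacobians of the $C_t$ have everywhere good reduction. Then (i) holds.

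For (ii), extend the given embedding to $\bar K\hookrightarrow\C$; this identifies the algebraic numbers in $\bar K$ with $\bar\Q$. Apply Theorem~\ref{ThmB} to $X'_\C$, and let $t,t'$ index the two curves attached to $p$. Let $O$ be either of the two orbits of Proposition~\ref{prop:curves}. As $|O|$ is even,
\[
\prod_{b\in O}s_{C'_t}(b)s_{C'_{t'}}(b)=(\eta_t\eta_{t'})^{|O|}\prod_{b\in O}s_{C_t}(b)s_{C_{t'}}(b)=-1\ .
\]
So $s_{C_t'}$ and $s_{C'_{t'}}$ take the value $-1$ a different number of times on $O$. Both the tame and the wild orbit are thus unbalanced for $C'_t,C'_{t'}$.

The surface $(C'_t\times C'_{t'})/G$ is defined over $\bar\Q$ and is dominated by $X'_\C$. By spreading out and specializing the rational map, it is dominated by $X'_{\bar K}$, and so by any variety which dominates $X'_{\bar K}$. Theorem~\ref{ThmC} shows that no such variety has potentially good reduction.
\end{proof}

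\begin{proof}[Proof of Corollary~\ref{CorA}]
Suppose that $p\in S$ is not invertible in $\Lambda$. We may replace $\Lambda$ by a finitely generated subring over which the scheme is defined, and then by its normalization; $p$ is still not invertible. Since $\Lambda$ is flat and of finite type over $\Z$, there is then a homomorphism $\Lambda\to\roi_K$ for some finite extension $K/\Q_p$.

Let $F_1\subset\Lambda\otimes\Q$ be the algebraic closure of $\Q$ in the fraction field of $\Lambda$. Choose an embedding $K\hookrightarrow\C$ which extends the inclusion $F_1\subset\C$. We now have two complex points of $\Spec\Lambda$, and both lie on the connected variety $\Spec((\Lambda\otimes\Q)\otimes_{F_1}\C)$. The fibres over them are therefore homeomorphic. So the fibre over $K$ has the real cohomology algebra of $X(\C)$ and has good reduction. This contradicts Theorem~\ref{ThmA} (ii).
\end{proof}

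\end{document}
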